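# Taming local systems by covers of bounded degree: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault and Srinivas proved that $\ell$-adic local systems of bounded rank and ramification become tame outside codimension 2 on a cover of bounded degree. We give a short proof from textbook facts. The bound is explicit and depends only on the characteristic, the rank and the multiplicities of the bounding divisor. In a separate final section we extend their rank one Lefschetz theorem to every rank, which answers a question of Deligne.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\ell\ne p$ be a prime. Let $X$ be a smooth connected $k$-variety, $\bar X$ a normal compactification, and $D$ an effective Cartier divisor supported on $\bar X\setminus X$. A $\bar{\mathbb Q}_\ell$-local system $\mathcal F$ on $X$ has *ramification bounded by $D$* if
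$$\operatorname{Sw}(\iota^*\mathcal F)\le \iota^*D$$
for every map $\iota$ from a smooth connected projective curve to $\bar X$ whose image meets $X$.

Put $K=k(X)$. For a finite separable extension $L/K$, let $X_L\subset\bar X_L$ be the normalizations of $X\subset\bar X$ in $L$. A *boundary divisor* of $\bar X_L$ is a prime divisor disjoint from $X_L$.

**Theorem A.** *Let $r\ge1$ and $s\ge 0$ be integers, and suppose that all multiplicities of $D$ are at most $s$. Put*
$$M=r!\,(r^2p^{rs})^r.$$
*For every $\mathcal F$ of rank at most $r$ with ramification bounded by $D$, there is a separable extension $L/K$ of degree at most $M$ such that $\mathcal F|_{X_L}$ is tame at the generic point of every boundary divisor of $\bar X_L$.*

This gives the boundedness theorem [ES, Theorem 1.1] in full. The cover $X_L\to X$ is normal, connected, finite and generically étale. Let $\Sigma$ be the union of the singular locus of $\bar X_L$, the singular locus of its reduced boundary, and the boundary components of codimension at least 2. Then $\Sigma$ has codimension at least 2. Outside $\Sigma$ the boundary is a smooth divisor, along which $\mathcal F|_{X_L}$ is tame.

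### The previous proof

The only earlier proof I know is that of Esnault and Srinivas [ES]. It rests on the work of Esnault, Kindler and Srinivas [EKS]. I keep their plan of first bounding the image of wild inertia and then killing it. I also keep their use of Hasse–Arf to bound an exponent. The other ingredients are removed or replaced.

| Step | In [ES] and [EKS] | Here |
|---|---|---|
| Reduce to $\mathbb A^d\subset\mathbb P^d$ | Finite étale maps to $\mathbb A^d$, change of compactification, conductors of direct images | Not needed |
| Pass to a curve | Recover the whole inertia group, by Zhang's unibranch Bertini theorem | One Artin–Schreier equation |
| Bound wild inertia | Jordan's theorem, a bound on the $\ell$-part of inertia, base change for conductors | Monomial matrices and a determinant |
| Kill it locally | A section from Harbater–Katz–Gabber, Schur–Zassenhaus, a centralizer argument | A complement to wild inertia |
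| Globalize | The Harbater–Katz–Gabber theorem | Approximate one polynomial |

Two observations make this possible. First, a determinant reduces the bound to a character of $p$-power order. Such a character keeps its order on a curve as soon as its power of order $p$ stays nontrivial. Second, the cover may ramify inside $X$. So weak approximation constructs it, at all boundary divisors at once.

**Sections 2–4 contain the whole proof of Theorem A.** They use no result of [ES] or [EKS].

### What else is new

The bound from [ES] depends on $\ell$ and on the degree of a map to affine space. Ours depends on neither. Moreover, for a wild inertia image $Q$, the construction in [ES] gives degree at most $(|Q|\cdot|Q|!)!$, whereas ours gives the least possible degree $|Q|$. Section 5 proves this minimality, and improves $M$ to a polynomial in $s$ of optimal degree.

Section 6 proves the following application.

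**Theorem B.** *Suppose that $\bar X$ is projective of positive dimension. Given $r$ and $D$, there is a smooth connected curve $C\subset X$ such that every $\mathcal F$ of rank at most $r$ with ramification bounded by $D$ has the same monodromy group on $C$ as on $X$.*

This was asked by Deligne; see [ES, §1]. The case $r=1$ is [ES, Theorem 1.2], proved there with work of Kerz–Saito and tight closure. Hu and Teyssier [HT] prove a version for finite coefficients, using characteristic cycles. I know no earlier proof of Theorem B for $r>1$.

## 2. Test curves

In Sections 2–5, $\mathcal F$ is as in Theorem A and $\rho$ is the corresponding representation of $\pi_1(X)$.

Let $I_c$ be the absolute inertia group at a closed point $c$ of a smooth $k$-curve. We use three standard facts [S1, Ch. IV; K, Ch. 1].

1. If a representation of $I_c$ has Swan conductor at most $N$, then the upper ramification groups $I_c^x$ with $x>N$ act trivially. The Swan conductor of a character of finite order is its last upper jump, or $0$ if it is tame.
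2. If $f$ has a pole at $c$ of order $m$ prime to $p$, then the character defined by $y^p-y=f$ has Swan conductor $m$.
3. A character of $I_c$ of order $p^n$ has Swan conductor at least $n$.

Fact 3 is a consequence of Hasse–Arf. The graded pieces of the ramification filtration on $\mathbb Z/p^n$ are killed by $p$. So there are $n$ distinct upper jumps, and these are positive integers.

Now let $L/K$ be finite separable. Let $E$ be a boundary divisor of $\bar X_L$, with ramification index $e$ over $\bar X$. Take a closed point $c\in E$ near which $\bar X_L$ and $E$ are smooth and $E$ is the whole boundary. A *test curve* for $E$ is a smooth locally closed curve through such a point $c$, transversal to $E$ there. Every transversal tangent direction at $c$ is realized by a test curve.

The pullback of $D$ to a test curve has multiplicity at most $es$ at $c$. Apply the hypothesis on $\mathcal F$ to the smooth completion of the curve. By Fact 1,
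$$\operatorname{Sw}_c(\theta)\le es\quad\text{for every finite order character $\theta$ of $I_c$ that factors through $\rho(I_c)$.}\tag{1}$$

The next lemma is a classical Artin–Schreier computation.

**Lemma 1.** *Let $\psi:\pi_1(X_L)\to\mathbb Z/p$ be ramified at $E$. Represent it by an equation $y^p-y=f$, where $f\in L$ has the least possible pole order $m$ along $E$. Then some test curve for $E$ satisfies*
$$\operatorname{Sw}_c(\psi)\ge\max(1,m-1).$$

*Proof.* Since $\psi$ is ramified, $m\ge1$. Write $f=au^{-m}$, with $u$ a uniformizer and $a$ a unit at the generic point of $E$. Choose $c\in E$ general. On a test curve through $c$, the function $u$ is a local parameter and
$$f=a_0u^{-m}+a_1u^{1-m}+\cdots,\qquad a_0=a(c)\ne0.$$
If $p\nmid m$, the Swan conductor is $m$ by Fact 2.

Suppose that $p\mid m$. Then $a|_E$ is not a $p$-th power in $k(E)$. Otherwise we could lower $m$ by subtracting $g^p-g$ from $f$, where $g=bu^{-m/p}$ and $b^p|_E=a|_E$. As $k$ is perfect, it follows that $d(a|_E)\neq0$. So $da$ and $du$ are linearly independent at the general point $c$. Hence $a_1$ takes every value in $k$ as the tangent direction varies.

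On the curve, replacing $a_0u^{-m}$ by $a_0^{1/p}u^{-m/p}$ does not change the character. The coefficient of $u^{1-m}$ is then $a_1$, or $a_1+a_0^{1/2}$ if $m=p=2$. Choose the direction so that this coefficient is nonzero. By Fact 2, the Swan conductor is $m-1\ge1$. ∎

## 3. Bounding wild inertia

For a boundary divisor $Z$ of $\bar X$, let $K_Z$ be the completion of $K$ at $Z$. Write $P_Z\subset I_Z\subset G_Z$ for its wild inertia, inertia and absolute Galois groups. Tameness at $Z$ means that $\rho(P_Z)=1$.

Reducing a stable lattice gives a representation $\bar\rho:\pi_1(X)\to \mathrm{GL}(V)$ over $\bar{\mathbb F}_\ell$ with finite image. The kernel of reduction is pro-$\ell$, while $P_Z$ is pro-$p$. So $\rho(P_Z)\cong\bar\rho(P_Z)$ is a finite $p$-group.

**Proposition 2.** *For every boundary divisor $Z$ of $\bar X$, we have $|\rho(P_Z)|\le M$.*

*Proof.* Let $F/K$ be the Galois extension cut out by $\bar\rho$. Then $I=\bar\rho(I_Z)$ is the inertia group of a divisor $\tilde E$ of $\bar X_F$ above $Z$. The $p$-group $Q=\bar\rho(P_Z)$ is normal in $I$.

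Representations of a $p$-group over $\bar{\mathbb F}_\ell$ are sums of representations induced from characters [S3, §§8.5, 15.5]. So in a suitable basis $Q$ consists of monomial matrices. Let $T\subset Q$ be the subgroup of diagonal matrices. Then $Q/T$ embeds in the symmetric group $S_r$.

Let $q$ be the largest power of $p$ with $q\le r$. Every element of $p$-power order in $S_r$ is killed by $q$. Therefore
$$A=\langle g^q: g\in Q\rangle$$
is contained in $T$. It is normal in $I$, so $I$ permutes the eigenspaces of $A$ in $V$.

Let $V_\chi\neq0$ be one of these eigenspaces, on which $A$ acts by $\chi$. Let $w$ be its dimension, $H\subset I$ its stabilizer, and $h=[I:H]$. Then $hw\le r$. Let $\theta$ be the $p$-primary part of the character $\det V_\chi$ of $H$, and let $p^n$ be its order. Since $A$ is a $p$-group,
$$\theta|_A=\chi^w.$$

We claim that $n\le hs$, and may assume $n\ge1$. Put $L=F^H$, and let $E\subset\bar X_L$ be the image of $\tilde E$. The extension $F^I/K$ is unramified at the place below $\tilde E$. So the ramification index of $E$ over $Z$ satisfies $e\le [L:F^I]=h$.

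View $\theta$ as a character of $\pi_1(X_L)$. It factors through $\rho$. The inertia group of $F/L$ at $\tilde E$ is all of $H$, so the character $\theta^{p^{n-1}}$ of order $p$ is ramified at $E$. By Lemma 1 it is nontrivial on $I_c$ for some test curve. Thus $\theta|_{I_c}$ still has order $p^n$. Fact 3 and (1) give
$$n\le \operatorname{Sw}_c(\theta)\le es\le hs,\tag{2}$$
which proves the claim.

So every $\chi$ occurring in $V$ has order at most $wp^n\le rp^{rs}$. These orders are powers of $p$, so $A$ has exponent at most $rp^{rs}$. Hence $Q$ has exponent at most $r^2p^{rs}$. Counting diagonal entries gives $|T|\le(r^2p^{rs})^r$, and therefore $|Q|\le r!\,|T|\le M$. ∎

## 4. Killing wild inertia

Put $\nu_Z=|\rho(P_Z)|$ and $\nu=\max_Z\nu_Z$, where $Z$ runs over the finitely many boundary divisors of $\bar X$. If there are none, put $\nu=1$.

**Proposition 3.** *There is a separable extension $L/K$ of degree at most $\nu$ such that $\mathcal F|_{X_L}$ is tame at every boundary divisor of $\bar X_L$.*

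*Proof. Local step.* The subgroup $P_Z$ has a closed complement in $G_Z$. This is well known [KPR], and we recall the reason. The group $I_Z/P_Z$ has order prime to $p$. The group $G_Z/I_Z$ is the absolute Galois group of a field of characteristic $p$, so it has $p$-cohomological dimension at most $1$ [S2, II.2.2]. Hence $\operatorname{cd}_p(G_Z/P_Z)\le1$ [S2, I.3.3]. So every extension of $G_Z/P_Z$ by a pro-$p$ group splits [S2, I.3.4].

Write $G_Z=P_Z\rtimes J$ and $N=P_Z\cap\ker\rho$. Since $N$ is normal in $G_Z$, the product $NJ$ is a closed subgroup of index $\nu_Z$. Its fixed field $L_Z$ has degree $\nu_Z$ over $K_Z$. The wild inertia group of $L_Z$ is $NJ\cap P_Z=N$, so $\rho$ is tame over $L_Z$.

*Global step.* All the $\nu_Z$ are powers of $p$, so they divide $\nu$. An étale algebra over an infinite field is generated by one element. Thus there are monic separable polynomials $f_Z$ of degree $\nu$ with
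$$K_Z[x]/(f_Z)\cong L_Z\times\dots\times L_Z\qquad(\nu/\nu_Z\text{ factors}).$$
By Krasner's lemma, a small change in the coefficients of a monic separable polynomial over $K_Z$ does not change the algebra it defines. By weak approximation, there is therefore one monic separable $f\in K[x]$ of degree $\nu$ with
$$K_Z[x]/(f)\cong K_Z[x]/(f_Z)\quad\text{for all }Z.$$

Let $L$ be a field factor of $K[x]/(f)$. Every boundary divisor of $\bar X_L$ lies over some $Z$. The completion of $L$ there is a factor of $K_Z[x]/(f)$, so it is $K_Z$-isomorphic to $L_Z$. Hence $\rho$ is tame there. ∎

**Proof of Theorem A.** Proposition 2 says that $\nu\le M$. Apply Proposition 3. ∎

## 5. Sharpness

**The least degree is exactly $\nu$.** Let $L/K$ be finite separable, with $\mathcal F$ tame at all boundary divisors of $\bar X_L$. A completion of $L$ above $Z$ corresponds to an open subgroup $U\subset G_Z$ with $U\cap P_Z\subset\ker\rho$. Its degree $[G_Z:U]$ is divisible by $[P_Z:U\cap P_Z]$, hence by $\nu_Z$. Summing the local degrees shows that $\nu_Z$ divides $[L:K]$ for every $Z$.

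**A polynomial bound.** Schmid's conductor formula for Witt vectors [G] improves Fact 3: a character of $I_c$ of order $p^n>1$ has Swan conductor at least $p^{n-1}$. For $s\ge1$, using this in (2) gives $wp^n\le pwhs\le prs$. Theorem A therefore holds with
$$M=r!\,(pr^2s)^r.$$

**The exponent of $s$ is optimal.** Take $a_1,\dots,a_r\in k$ linearly independent over $\mathbb F_p$. On $\mathbb A^1$, take the sum of the $r$ characters defined by the Witt vectors $(a_ix,0,\dots,0)$ of length $n$. Its Swan conductor at infinity is $s=rp^{n-1}$. Wild inertia there surjects onto $(\mathbb Z/p)^r$, hence onto $(\mathbb Z/p^n)^r$. So $\nu=(ps/r)^r$.

## 6. Application: Deligne's Lefschetz question

This section proves Theorem B and is not needed for Theorem A. Proposition 2 gives a bound on the different, and the Hodge index theorem turns this into connectedness. This use of the index theorem follows an idea of Nori [N]; see also [BC, Ch. 1].

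Call a connected Galois étale cover of $X$ an *$\mathcal F$-cover* if it is defined by a finite quotient of $\rho(\pi_1(X))$. A connected subvariety preserves the monodromy group if and only if every $\mathcal F$-cover stays connected over it. Let $\Delta$ be the sum of the boundary divisors of $\bar X$.

**Lemma 4.** *In the situation of Theorem A, put $b=p(s+1)M$. Let $F$ be the function field of an $\mathcal F$-cover. Then the different divisor $R$ of $\pi:\bar X_F\to\bar X$ satisfies $R\le b\,\pi^*\Delta$.*

*Proof.* We use the standard properties of the different [S1, III.4–6]. Let $v$ be the valuation of a boundary divisor of $\bar X_F$, normalized by $v(K^\times)=\mathbb Z$. Its wild inertia group $Q$ has order at most $M$ by Proposition 2. The extension $F^Q/K$ is tame at $v$, so its different has valuation less than $1$.

The extension $F/F^Q$ is a tower of at most $M-1$ cyclic extensions $L'/L$ of degree $p$, each ramified at $v$. For one of them take $y,f,m,u$ as in Lemma 1, so that $v(u)=1/e$. That lemma and (1) give $m\le es+1$. The generator $z=u^my$ of $L'/L$ satisfies the integral equation
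$$z^p-u^{m(p-1)}z-u^{mp}f=0.$$
The different of $L'/L$ divides the derivative $-u^{m(p-1)}$. So it has valuation at most $m(p-1)/e\le p(s+1)$. Adding along the tower gives the result. ∎

**Lemma 5.** *Let $\pi:Y\to S$ be a finite separable surjection of normal integral projective surfaces. Suppose that its different divisor satisfies $R\le\pi^*B$, with $B$ effective. Let $C$ be a smooth connected projective curve in the smooth locus of $S$, not contained in $B$. If $C^2>2B\cdot C$, then $\pi^{-1}(C)$ is irreducible.*

*Proof.* We use Mumford's intersection product on normal surfaces, defined by numerical pullback to a resolution [M, II(b)]. Every integral curve $\Gamma\subset Y$, of geometric genus $g(\Gamma)$, satisfies
$$2g(\Gamma)-2\le (K_Y+\Gamma)\cdot\Gamma.\tag{3}$$
To see this, let $\mu:Y'\to Y$ be the minimal resolution and $\Gamma'$ the strict transform. The divisor $K_{Y'}+\Gamma'$ has nonnegative degree on each exceptional curve. By negative definiteness, the exceptional divisor $\mu^*(K_Y+\Gamma)-(K_{Y'}+\Gamma')$ is effective. Intersecting with $\Gamma'$ and using adjunction gives (3).

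Let $n=\deg\pi$. Since $C\not\subset B$, the map $\pi$ is étale over the generic point of $C$. If $\pi^{-1}(C)$ is reducible, it has a component $\Gamma$ that is separable of degree $a\le n/2$ over $C$. As $C^2>0$, the Hodge index theorem gives
$$\Gamma^2\le\frac{(\Gamma\cdot\pi^*C)^2}{(\pi^*C)^2}=\frac{a^2}{n}\,C^2\le\frac a2\,C^2.$$

By duality $K_Y=\pi^*K_S+R$. The divisor $\pi^*B-R$ is effective and does not contain $\Gamma$, so $K_Y\cdot\Gamma\le a(K_S+B)\cdot C$. Adjunction for $C$, the Hurwitz formula and (3) now give
$$a(K_S+C)\cdot C=a(2g(C)-2)\le 2g(\Gamma)-2\le a(K_S+B)\cdot C+\frac a2\,C^2.$$
Thus $C^2\le 2B\cdot C$, a contradiction. ∎

We use Bertini's theorems in the following forms. A general hyperplane section of a normal integral projective variety of dimension at least 2 is normal and integral [Se], and it is smooth where the variety is smooth. The preimage of a general hyperplane, under a map from an irreducible variety to projective space with image of dimension at least 2, is irreducible [J, Théorème 6.3].

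**Proof of Theorem B.** We use induction on $d=\dim X$. For $d=1$ take $C=X$.

For $d\ge2$, fix a projective embedding of $\bar X$. Let $b$ be the constant of Lemma 4 for $r$ and $s=\deg D$. Choose an integer $t$ with
$$t\deg\bar X>2b\deg\Delta.$$
Let $\bar X'$ be a general hypersurface section of degree $t$. It is normal and integral, and $X'=X\cap\bar X'$ is smooth and nonempty. These choices do not depend on $\mathcal F$.

Let $W\to X$ be an $\mathcal F$-cover, for any $\mathcal F$ as in the theorem. Choose a general two-dimensional linear section $S$ of $\bar X$, which may depend on $W$. If $d=2$, take $S=\bar X$. By Bertini's theorems:

- $S$ is normal and integral, $S\cap X$ is smooth, and $W$ stays connected over $S\cap X$;
- $C_0=S\cap\bar X'$ is a smooth connected curve meeting $X$;
- the sum $\Delta_S$ of the boundary curves of $S$ has degree at most $\deg\Delta$.

The restriction $\mathcal F|_{S\cap X}$ has ramification bounded by $D|_S$, whose multiplicities are at most $\deg D$. So Lemma 4 applies on $S$ with the same constant $b$. The curve $C_0$ is a smooth Cartier divisor, so it lies in the smooth locus of $S$. Also
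$$C_0^2=t^2\deg\bar X>2bt\deg\Delta\ge 2b\,\Delta_S\cdot C_0.$$
By Lemma 5 with $B=b\Delta_S$, the cover $W$ stays connected over $C_0\cap X$. It therefore stays connected over the connected variety $X'\supset C_0\cap X$.

Thus every $\mathcal F$ keeps its monodromy group on $X'$. Its restriction has ramification bounded by $D|_{\bar X'}$, so the induction hypothesis for $X'$ provides the curve. ∎
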